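# The Dirac operator under collapse with a lower Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Roos described the limit of the Dirac operator when spin manifolds collapse with bounded sectional curvature to a smooth manifold. We remove the smoothness assumption and replace the sectional curvature bound by a lower Ricci bound. Along a subsequence, the signed spectrum converges to that of a first order operator on a Clifford bundle of constant rank over the limit space, and Roos's formula persists. For bounded sectional curvature we compute the coefficients and the domain over an arbitrary singular limit. Without collapse we recover the classical Dirac operator.

## 1. Introduction

Fix $m\ge2$, $K\ge0$ and $d>0$. Let $\mathcal M$ be the class of closed connected Riemannian $m$-manifolds with a spin structure and with
$$\mathrm{Ric}\ge-K,\qquad \mathrm{diam}\le d .$$
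Their spinor bundles have rank $N=2^{\lfloor m/2\rfloor}$. Throughout, $M_i\in\mathcal M$ has normalized volume $\mu_i$ and Dirac operator $D_i$, and $(M_i,\mu_i)\to(X,\mu)$ in the measured Gromov–Hausdorff sense. The limit has a measurable tangent bundle $TX$ of constant rank $n\le m$ [CC, CN, G]. We write $e_1,\dots,e_n$ for a measurable orthonormal frame.

### Previous results

Following the work of Ammann and Bär on circle bundles [AB], the best general results I know assume $|\sec|\le1$.

* Lott [L, Theorem 2] approximated the spectrum by that of a first order operator on $X$ when $X$ is smooth. Roos [R2] identified the limit in this case as a twisted Dirac operator plus an explicit $C^{0,\alpha}$ potential. She treated collapse of codimension one in [R1].
* For arbitrary $X$, Lott [L, Theorem 3] proved that the spectra of $|D_i|$ subconverge to the spectrum of $\sqrt{\Delta+\mathcal V}$ on a limit of frame bundles, for some $\mathcal V\in L^\infty$. This loses the signs of the eigenvalues. His first order result [L, Theorem 6] concerns a given equivariant Riemannian affine fibre bundle.

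Farsi and Latrémolière [FL] study collapsing bundles as spectral triples. Under Ricci bounds, spectral convergence is known for second order operators: the scalar Laplacian [CC], connection Laplacians [K, Ha], and, under two-sided bounds without collapse, the Hodge Laplacian on 1-forms [Ho].

### New results

**Theorem A.** After passing to a subsequence, there are a measurable Hermitian bundle $S$ over $X$ and a self-adjoint operator $D$ on $L^2(S,\mu)$ with compact resolvent such that the following hold.

1. If $\pm\Lambda\notin\operatorname{spec}D$, the eigenvalues of $D_i$ in $[-\Lambda,\Lambda]$ converge to those of $D$, with signs and multiplicities.
2. The rank of $S$ is almost everywhere equal to a constant $r\le N$. The case $r=0$ occurs exactly when the whole spectrum diverges.
3. The bounded sections in $\operatorname{dom}D$ form a core $\mathcal T$, on which
$$D=\sum_a c(e_a)\nabla^S_{e_a}+\frac12c(H)+\frac12\sum_{a<b}\mathcal A(e_a,e_b)c(e_a)c(e_b)+\mathcal Z. \tag{1.1}$$

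The terms in (1.1) are as follows.

* $c$ is a Clifford multiplication of $TX$ on $S$, and $[D,f]=c(\nabla f)$ for Lipschitz $f$.
* $\nabla^S$ is a metric Clifford connection, defined on $\mathcal T$.
* $H$ is the drift of $\mu$, given by $\Delta u=\operatorname{tr}\operatorname{Hess}u+\langle H,\nabla u\rangle$.
* $\mathcal A$ is a 2-form with values in skew-Hermitian endomorphisms. It is the limiting O'Neill tensor in the sense of (5.3).
* $\mathcal Z$ is a Hermitian endomorphism. Both $\mathcal Z$ and the values of $\mathcal A$ anticommute with $c$.

Part 2 has the following consequence for a single manifold.

**Corollary.** For $\Lambda,\varepsilon>0$ there is $C=C(m,K,d,\Lambda,\varepsilon)$ with the following property. If $M\in\mathcal M$ has scalar curvature greater than $C$ on one ball of radius $\varepsilon$, then $M$ has no Dirac eigenvalue in $[-\Lambda,\Lambda]$. In particular $\hat A(M)=0$.

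In Theorem A the coefficients are only claimed to be measurable. With bounded sectional curvature they are explicit. In that case Fukaya's theory writes $X=Y/\mathcal G$. Here $(Y,g)$ is an $m$-manifold with a $C^{1,\alpha}$ metric, and $\mathcal G$ is a pseudogroup of isometries with nilpotent Lie algebra $\mathfrak n$. The spin structures determine a lift $\hat{\mathcal G}$ acting on the spinors of $Y$ (see Section 6). Let $Y_0$ be the set where no nonzero element of $\mathfrak n$ vanishes. Its image $X_0$ is the orbifold part of $X$.

**Theorem B.** Suppose $|\sec_{M_i}|\le1$, with $X$ arbitrary. After passing to a further subsequence:

1. $D$ is the Dirac operator of $g$, with domain the $\hat{\mathcal G}$-invariant spinors in $W^{1,2}_{\rm loc}(Y)$. Over the principal stratum, $S$ is the vector bundle of spinors fixed by the isotropy group.
2. On $Y_0$, let $A$ be O'Neill's integrability tensor of the orbits. Let $\xi_1,\dots,\xi_{m-n}$ be a basis of $\mathfrak n$ that is orthonormal at the point considered. Then
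$$\mathcal A=c(A),\qquad \nabla^S_V=\nabla_V-\frac12\sum_bc(e_b)c(A(V,e_b)),$$
$$H=\nabla\log|\xi_1\wedge\dots\wedge\xi_{m-n}|,\qquad \mathcal Z=-\frac18\sum_{j,k,l}\langle[\xi_j,\xi_k],\xi_l\rangle\, c(\xi_j)c(\xi_k)c(\xi_l).$$
These coefficients are locally $C^{0,\alpha}$ for every $\alpha<1$.
3. $D$ is essentially self-adjoint on the elements of its domain with compact support in $X_0$.

If $X$ is a Riemannian manifold, every orbit is principal, and conjugation by the square root of the density of $\mu$ removes $c(H)$. Theorem B then gives the main theorem of [R2].

Say that a closed set $F\subset X$ has *zero capacity* if there are Lipschitz functions $\eta_j:X\to[0,1]$, vanishing near $F$, with $\eta_j\to1$ in $W^{1,2}$.

**Theorem C.** Suppose $M_i\in\mathcal M$ and $\inf\operatorname{vol}M_i>0$. Then $r=N$, and $H$, $\mathcal A$, $\mathcal Z$ vanish. Suppose also that an open set $X'\subset X$ is a smooth Riemannian manifold whose complement has zero capacity. Then $X'$ has a spin structure for which $D$ is the closure of the classical Dirac operator on $C_c^\infty(\Sigma X')$.

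Thus, under a lower Ricci bound, Gromov–Hausdorff convergence to a closed smooth $m$-manifold forces the Dirac spectra to subconverge to a Dirac spectrum of that manifold.

### Method

No fibration theorem is available under a lower Ricci bound. Our substitute is Proposition 2.3: parallel transport along the gradient flow of a Laplace eigenfunction preserves $L^2$-compactness of spinors, uniformly on $\mathcal M$. This works because only the Ricci tensor occurs in $[D,\nabla_b]$.

The proof adapts the heat semigroup commutator of Ambrosio–Trevisan [AT] and the logarithmic estimates of Crippa–De Lellis [CD] and Bresch–Jabin [BJ]. The use of flows to prove constancy of a dimension comes from Colding–Naber [CN] and Bruè–Semola [BS]. The construction of the limit Hilbert space is in the spirit of [KS, K].

## 2. Estimates on one manifold

We use $c(v)^2=-|v|^2$ and $\Delta=\operatorname{div}\nabla$. The $L^2$ product for the normalized volume is $(\cdot,\cdot)$.

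In this section $D$ is the Dirac operator of some $M\in\mathcal M$. Put $P_t=e^{-tD^2}$ and $\|\psi\|_D^2=\|\psi\|_2^2+\|D\psi\|_2^2$. Constants are uniform on $\mathcal M$. With $Q=\mathrm{Ric}+K\ge0$, the Lichnerowicz formula gives
$$\int\Big(|\nabla\psi|^2+\tfrac14(\operatorname{tr}Q)|\psi|^2\Big)=\|D\psi\|_2^2+\tfrac{mK}4\|\psi\|_2^2. \tag{2.1}$$
Since $|D\psi|^2\le m|\nabla\psi|^2$, the norm $\|\cdot\|_D$ is uniformly equivalent to the $W^{1,2}$ norm.

**Lemma 2.1.** For $0<t\le1$ we have $\|DP_t\psi\|_\infty\le Ct^{-1/2}\|\psi\|_\infty$. For $\Lambda\ge1$, the spectral subspace of $[-\Lambda,\Lambda]$ has dimension at most $C\Lambda^m$, and its elements satisfy $\|\psi\|_\infty\le C\Lambda^{m/2}\|\psi\|_2$.

*Proof.* By the Lichnerowicz formula, every solution of $\partial_t\phi=-D^2\phi$ satisfies
$$\big(\partial_t-\Delta-\tfrac{mK}2\big)|\phi|^2\le-2|\nabla\phi|^2\le-\tfrac2m|D\phi|^2.$$
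Apply this to $P_t\psi$ and to $DP_t\psi$. The maximum principle gives
$$|P_t\psi|^2+\tfrac{2t}m|DP_t\psi|^2\le e^{mKt/2}\,e^{t\Delta}|\psi|^2,$$
which proves the first claim.

The Li–Yau and Bishop–Gromov inequalities give $\|e^{t\Delta}\|_{L^1\to L^\infty}\le Ct^{-m/2}$. Hence $\|P_t\|_{L^2\to L^\infty}\le Ct^{-m/4}$. Taking $t=\Lambda^{-2}$ proves the sup bound. An orthonormal basis of the spectral subspace therefore satisfies $\sum_k|\psi^k|^2\le NC^2\Lambda^m$ pointwise. Integration bounds the dimension. ∎

Now let $\Delta u=-\lambda u$, with $u$ real and $\|u\|_2=1$. Constants may also depend on an upper bound for $\lambda$. Put $b=\nabla u$. The standard sup and gradient estimates and the integrated Bochner formula give
$$\|u\|_\infty+\|b\|_\infty\le C,\qquad \int\big(|\operatorname{Hess}u|^2+Q(b,b)\big)=\lambda^2+K\lambda. \tag{2.2}$$
The operator $B=\nabla_b+\frac12\Delta u$ is skew-symmetric, so $R=[D,B]$ is symmetric.

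**Lemma 2.2.** $\|R\psi\|_1\le C\|\psi\|_D$.

*Proof.* In an orthonormal frame $E_j$, the spinor curvature satisfies $\sum_jc(E_j)R^\Sigma(E_j,b)=\frac12c(\mathrm{Ric}\,b)$. Thus
$$R\psi=\tfrac12c(Qb)\psi+\sum_jc(E_j)\nabla_{\nabla_{E_j}b}\psi-\tfrac{K+\lambda}2c(b)\psi.$$
Since $Q\ge0$, we have $|Qb|^2\le Q(b,b)\operatorname{tr}Q$. Apply Cauchy–Schwarz, (2.1) and (2.2). ∎

Let $\Phi_\tau$ be the flow of $b$. Its Jacobian is $J_\tau=\exp\int_0^\tau(\Delta u)\circ\Phi_s\,ds$. By (2.2), for $|\tau|\le1$,
$$C^{-1}\le J_\tau\le C,\qquad |J_\tau-1+\tau\lambda u|\le C\tau^2. \tag{2.3}$$
Define $(U_\tau\psi)(\Phi_\tau x)$ to be $J_\tau(x)^{-1/2}$ times the parallel transport of $\psi(x)$ along the flow line. Then $U_\tau$ is unitary and $\partial_\tau U_\tau\psi=-BU_\tau\psi$. Also $\|U_\tau\psi\|_\infty\le C\|\psi\|_\infty$ for $|\tau|\le1$.

**Proposition 2.3.** For smooth $\psi$, $|\tau|\le1$ and $\Lambda\ge2$,
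$$\|\mathbf 1_{|D|>\Lambda}\,U_\tau\psi\|_2^2\le\frac{C\,(\|\psi\|_\infty^2+\|\psi\|_D^2)}{\sqrt{\log\Lambda}}.$$

*Proof.* Normalize so that $\|\psi\|_\infty^2+\|\psi\|_D^2=1$. Put $\phi=U_\tau\psi$ and $q(t,\tau)=((1-P_t)\phi,\phi)$. Then $\partial_\tau q=-([B,P_t]\phi,\phi)$, and Duhamel's formula gives
$$[B,P_t]=\int_0^tP_{t-s}(DR+RD)P_s\,ds.$$
Use the symmetry of $R$, the substitution $s\mapsto t-s$, and Lemmas 2.1 and 2.2. This yields
$$|\partial_\tau q|\le2\int_0^t\|RP_s\phi\|_1\,\|DP_{t-s}\phi\|_\infty\,ds\le C\int_0^1\frac{a(t\theta)}{\sqrt{\theta(1-\theta)}}\,d\theta,$$
where $a(s)=\sqrt s\,\|P_s\phi\|_D$. By the spectral theorem,
$$\int_0^1a(s)^2\,\frac{ds}s\le\tfrac32\|\phi\|_2^2.$$
Minkowski's inequality now bounds $\partial_\tau q(\cdot,\tau)$ in $L^2((0,1),dt/t)$, uniformly in $\tau$. Since $q(t,0)\le t$, we obtain
$$\int_0^1q(t,\tau)^2\,\frac{dt}t\le C.$$
The function $q$ is nondecreasing in $t$, so $q(t,\tau)^2\log(1/t)\le C$. Finally, $q(\Lambda^{-2},\tau)\ge(1-e^{-1})\|\mathbf 1_{|D|>\Lambda}\phi\|_2^2$. ∎

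## 3. The limit operator

### Known facts about functions

Realize the convergence in a compact metric space $\Omega$. An $L^2$-bounded sequence converges weakly, $f_i\rightharpoonup f$, if $f_i\mu_i\to f\mu$ as measures. It converges strongly, $f_i\to f$, if the $L^2$ norms also converge. Continuous functions of finitely many uniformly bounded, strongly convergent sequences converge strongly. Multiplication by such a sequence preserves weak convergence.

Call a sequence of functions, vector fields or spinors *good* if it is bounded in both $L^\infty$ and $W^{1,2}$. Let $\mathcal F=W^{1,2}\cap L^\infty(X;\mathbb R)$. We use the following results from [CC, GMS, AH1, G].

**(S1)** A $W^{1,2}$-bounded sequence of functions subconverges strongly to an element of $W^{1,2}(X)$. Each $f\in\mathcal F$ is the limit of a good sequence with $\limsup\|\nabla f_i\|_2\le\|\nabla f\|_2$.

**(S2)** Along a subsequence, real orthonormal Laplace eigenfunctions converge strongly, together with their eigenvalues, to an eigenbasis of $L^2(X)$. The real span $\mathcal E$ of this basis is dense in $W^{1,2}$, and its gradients span $TX$ almost everywhere. For $u\in\mathcal E$, we write $u_i$ for the corresponding combination on $M_i$.

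**(S3)** If $u,v\in\mathcal E$ and $f_i\to f$ is good, then
$$\langle\nabla u_i,\nabla v_i\rangle\to\langle\nabla u,\nabla v\rangle,\qquad\langle\nabla f_i,\nabla u_i\rangle\rightharpoonup\langle\nabla f,\nabla u\rangle.$$
The first sequence is good, by (2.2).

**(S4)** Each $u\in\mathcal E$ has a symmetric $L^2$ Hessian satisfying, for $v,w\in\mathcal E$,
$$2\operatorname{Hess}u(\nabla v,\nabla w)=\langle\nabla v,\nabla\langle\nabla u,\nabla w\rangle\rangle+\langle\nabla w,\nabla\langle\nabla u,\nabla v\rangle\rangle-\langle\nabla u,\nabla\langle\nabla v,\nabla w\rangle\rangle.$$
Let $\mathcal V$ be the space of finite sums $\sum_jf^j\nabla u^j$ with $f^j\in\mathcal F$ and $u^j\in\mathcal E$. The Levi-Civita derivative and the $\mu$-divergence are defined on $\mathcal V$ and obey the usual product rules. Divergences integrate to zero.

### Construction of $S$ and $D$

Choose orthonormal eigenbases $D_i\psi_i^k=\lambda_i^k\psi_i^k$, ordered by $|\lambda_i^k|$. Pass to a subsequence such that $\lambda_i^k\to\lambda^k\in[-\infty,\infty]$ for every $k$. Let $I$ be the set of $k$ with $\lambda^k$ finite.

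For $k\in I$ the sequence $\psi_i^k$ is good, by Lemma 2.1 and (2.1). By (S1) we may assume that
$$\langle\psi_i^k,\psi_i^l\rangle\to G^{kl}\qquad(k,l\in I).$$
Passing to the limit in minors shows that $G(x)$ is positive semidefinite of rank at most $N$ for almost every $x$. Let $S_x$ be the Hermitian space spanned by vectors $\psi^k(x)$, $k\in I$, with Gram matrix $G(x)$. The sections $\psi^k$ define the measurable structure of $S$. They are bounded, and orthonormal in $L^2(S)$.

Call an $L^2$-bounded sequence of spinors *tight* if
$$\lim_{\Lambda\to\infty}\limsup_i\|\mathbf 1_{|D_i|>\Lambda}\phi_i\|_2=0.$$
Every $W^{1,2}$-bounded sequence is tight. By Lemma 2.1, for each $\Lambda$ there is a finite subset of $I$ which, for large $i$, contains every $k$ with $|\lambda_i^k|\le\Lambda$. Consequently, if $\phi_i$ is tight and $(\phi_i,\psi_i^k)\to a_k$ for $k\in I$, then
$$\|\phi_i\|_2^2\to\sum_{k\in I}|a_k|^2. \tag{3.1}$$

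Apply this to $\zeta\psi_i^l$, with $\zeta$ Lipschitz on $\Omega$. It gives Parseval's equality for $\zeta\psi^l$. These sections span a dense subspace, so $(\psi^k)_{k\in I}$ is an orthonormal basis of $L^2(S)$.

Define $D$ by $D\psi^k=\lambda^k\psi^k$. It is self-adjoint, has compact resolvent by Lemma 2.1, and satisfies Theorem A(1).

For an $L^2$-bounded sequence of spinors, write $\phi_i\rightharpoonup\phi$ if $(\phi_i,\psi_i^k)\to(\phi,\psi^k)$ for all $k\in I$. Write $\phi_i\to\phi$ if the norms also converge. As usual, the $L^2$ product of a weakly and a strongly convergent sequence converges.

**Lemma 3.1.**

(a) Tight sequences subconverge strongly. If $\phi_i\rightharpoonup\phi$ is bounded in $W^{1,2}$, then $\phi_i\to\phi\in\operatorname{dom}D$ and $D_i\phi_i\rightharpoonup D\phi$.

(b) In a product $f_i\phi_i$ or $\langle\phi_i,\chi_i\rangle$, suppose one factor is uniformly bounded and converges strongly. If the other converges strongly (weakly), the product converges strongly (weakly) to the product of the limits.

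(c) The limits of good sequences of spinors are exactly the elements of $\mathcal T=\operatorname{dom}D\cap L^\infty$.

*Proof.* Part (a) follows from (3.1) and $(D_i\phi_i,\psi_i^k)=\lambda_i^k(\phi_i,\psi_i^k)$.

For (b), call a sequence *elementary* if it is a fixed Lipschitz function on $\Omega$ or a fixed finite combination of the $\psi_i^k$, $k\in I$. Such sequences are uniformly bounded, and their limits are dense. So every strongly convergent sequence $a_i\to a$ can be approximated by elementary ones in the seminorm $\limsup_i\|\cdot\|_2$.

The strong statement holds for two elementary factors by construction. Approximation gives $|a_i|^2\mu_i\to|a|^2\mu$, so uniform bounds pass to strong limits. It also gives the strong statement when just one factor is elementary. Approximating the possibly unbounded factor then gives the general case. The weak statement follows by duality.

For (c), one inclusion is now clear. Conversely, let $\psi\in\mathcal T$. Partial sums of its eigenexpansion and a diagonal choice give a $W^{1,2}$-bounded sequence $\psi_i\to\psi$. For $L>\|\psi\|_\infty$, the sequence $\min(1,L/|\psi_i|)\psi_i$ is good. For any elementary $\chi_i\to\chi$,
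$$\limsup_i\|(|\psi_i|-L)_+\|_2\le\|\psi-\chi\|_2+\|(|\chi|-L)_+\|_2\le2\|\psi-\chi\|_2.$$
The right side can be made arbitrarily small, so the truncated sequence also converges to $\psi$. ∎

Thus $\mathcal T$ is an $\mathcal F$-module, and $\operatorname{Re}\langle\psi,\phi\rangle\in\mathcal F$ for $\psi,\phi\in\mathcal T$. It contains every $\psi^k$, so it is a core. Passing to a further subsequence changes none of $S$, $D$ and $\mathcal T$.

## 4. The rank is constant

*Proof of Theorem A(2).* Let $r$ be the essential supremum of $\dim S_x$. We may assume $r\ge1$. Put $E=\{x:\dim S_x=r\}$, so that $\mu(E)>0$.

Let $u$ be a nonconstant member of the Laplace eigenbasis, with eigenvalue $\lambda>0$. Fix $|\tau|\le1$. Let $\Phi_i$, $J_i$ and $U_i$ be the time-$\tau$ flow, Jacobian and transport associated with $u_i$.

Fix a finite set $I'\subset I$. Let $h_i$ be the sum of the pointwise Gram determinants of all $r$-tuples from $\{\psi_i^k\}_{k\in I'}$. Then $h_i\to h$, where $h$ is the same expression in the $\psi^k$. Define $h_i'$ in the same way from the spinors $U_i\psi_i^k$. Parallel transport is isometric, so
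$$h_i=J_i^{\,r}\,(h_i'\circ\Phi_i)\le C\,h_i'\circ\Phi_i.$$

By Proposition 2.3, the uniformly bounded sequences $U_i\psi_i^k$ are tight. Along a subsequence they converge strongly to sections of $S$. Hence $h_i'\to h'$, and $h'=0$ almost everywhere outside $E$.

Put $\eta(t)=\min(Lt,1)$, with $L>0$. A change of variables gives
$$\int\eta(h_i)J_i\,d\mu_i\le\int\eta(Ch_i')\,d\mu_i\longrightarrow\int\eta(Ch')\,d\mu\le\mu(E).$$
By (2.3),
$$\int\eta(h)(1-\tau\lambda u)\,d\mu\le\mu(E)+C\tau^2,$$
with $C$ independent of $L$, $I'$ and $\tau$.

Let $L\to\infty$, and then let $I'$ exhaust $I$. The sets $\{h>0\}$ increase to $E$, so
$$-\tau\lambda\int_Eu\,d\mu\le C\tau^2\qquad(|\tau|\le1).$$
Therefore $\int_Eu\,d\mu=0$. This holds for every nonconstant basis eigenfunction, so $\mathbf 1_E$ is constant and $\mu(E)=1$. ∎

*Proof of the Corollary.* Suppose that each $M_i\in\mathcal M$ has an eigenvalue in $[-\Lambda,\Lambda]$ and has $\mathrm{scal}>i$ on $B(x_i,\varepsilon)$. Pass to a limit as above, with $x_i\to x$. Then $r\ge1$.

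Choose a Lipschitz function $\zeta$ on $\Omega$, supported in $B(x,\varepsilon/2)$, with $\zeta(x)=1$. The rank is constant and $\mu$ has full support, so $\zeta\psi^k\ne0$ for some $k$. The spinors $\zeta\psi_i^k$ have bounded graph norm, and their $L^2$ norms stay away from zero. For large $i$ they are supported where $\mathrm{scal}>i$. This contradicts (2.1). The statement about $\hat A$ follows from the index theorem. ∎

## 5. The formula for $D$

We prove Theorem A(3). Below, $\psi,\phi\in\mathcal T$ and $f\in\mathcal F$ have good approximations $\psi_i,\phi_i,f_i$. For $V=\sum f^j\nabla u^j\in\mathcal V$ put $V_i=\sum f_i^j\nabla u_i^j$. This is a good sequence. By (S3) and (S4), for $V,W,V'\in\mathcal V$,
$$\langle V_i,W_i\rangle\to\langle V,W\rangle,\qquad V_if_i\rightharpoonup Vf,\qquad\langle\nabla_{V_i}W_i,V_i'\rangle\rightharpoonup\langle\nabla_VW,V'\rangle.$$

**Tensoriality.** An $\mathcal F$-linear map from $\mathcal V$ or $\mathcal T$ to the measurable sections of a bundle is induced by a measurable bundle map.

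To see this, regard the source bundle as a real bundle of rank $q$. Choose $w_1,\dots,w_q$ from a countable spanning family, with Gram determinant $\delta$. Inner products lie in $\mathcal F$. So Cramer's rule gives $\delta w=\sum f_jw_j$ with $f_j\in\mathcal F$, for each $w$ in the module. On $\{\delta\ne0\}$ the map is therefore determined pointwise by its values on the $w_j$. Countably many such sets cover almost all of $X$. The same argument applies to multilinear maps.

For example, $V\mapsto\operatorname{div}V-\operatorname{tr}\nabla V$ is $\mathcal F$-linear. It defines the vector field $H$.

**Clifford multiplication.** Lemma 3.1 gives
$$c(\nabla f_i)\psi_i=[D_i,f_i]\psi_i\rightharpoonup[D,f]\psi. \tag{5.1}$$
Hence the good sequence $c(V_i)\psi_i$ converges strongly to
$$c(V)\psi:=\sum_jf^j[D,u^j]\psi\in\mathcal T.$$
In the limit, $|c(V)\psi|=|V||\psi|$, so this is well defined. Bilinearity over $\mathcal F$, skew-symmetry and the Clifford relation also pass to the limit. Thus $c$ is a pointwise Clifford multiplication. By duality, $\chi_i\rightharpoonup\chi$ implies $c(V_i)\chi_i\rightharpoonup c(V)\chi$.

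By (5.1) and (S1), $\|[D,f]\psi\|_2\le C_\psi\|\nabla f\|_2$. Since $\mathcal E$ is dense in $W^{1,2}$, it follows that $[D,f]\psi=c(\nabla f)\psi$ for all $f\in\mathcal F$.

Applying this to the cutoffs $\eta_j$ in the definition of capacity shows that $\eta_j\psi\to\psi$ in graph norm. We record the consequence:

**(Cap)** If $F$ has zero capacity, the elements of $\mathcal T$ vanishing near $F$ form a core.

**A metric connection.** On $M_i$ we have $\{D_i,c(\nabla u_i)\}=-2\nabla_{\nabla u_i}-\Delta u_i$. Hence $\nabla_{\nabla u_i}\psi_i$ converges weakly to
$$\bar\nabla_{\nabla u}\psi:=-\tfrac12\big(\{D,c(\nabla u)\}+\Delta u\big)\psi. \tag{5.2}$$
It follows that $\nabla_{V_i}\psi_i\rightharpoonup\bar\nabla_V\psi:=\sum f^j\bar\nabla_{\nabla u^j}\psi$.

If $V=0$, then $\|\nabla_{V_i}\psi_i\|_1\le C\|V_i\|_2\to0$. Testing against the uniformly bounded $\psi_i^k$ shows that the limit vanishes. Thus $\bar\nabla_V\psi$ is well defined and tensorial in $V$. Passing to weak limits gives
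$$\bar\nabla_V(f\psi)=(Vf)\psi+f\bar\nabla_V\psi,\qquad V\langle\psi,\phi\rangle=\langle\bar\nabla_V\psi,\phi\rangle+\langle\psi,\bar\nabla_V\phi\rangle.$$

**The O'Neill term.** Define
$$\mathcal A(V,W)\psi=[\bar\nabla_V,c(W)]\psi-c(\nabla_VW)\psi.$$
This is $\mathcal F$-trilinear, hence a tensor. On $M_i$ we have $[\nabla_{V_i},c(W_i)]=c(\nabla_{V_i}W_i)$, so
$$c(\nabla_{V_i}W_i)\psi_i\rightharpoonup c(\nabla_VW)\psi+\mathcal A(V,W)\psi. \tag{5.3}$$
In particular $\mathcal A(V,W)$ is skew-Hermitian. Passing to the limit in
$$\{c(\nabla_{V_i}W_i),c(V_i')\}\psi_i=-2\langle\nabla_{V_i}W_i,V_i'\rangle\psi_i$$
shows that it anticommutes with $c(V')$.

For gradients $V=\nabla u$ and $W=\nabla v$, the identity $\nabla_VW+\nabla_WV=\nabla\langle V,W\rangle$ holds both on $M_i$ and on $X$. Compare (5.3) with (5.1) for $f_i=\langle\nabla u_i,\nabla v_i\rangle$. This gives $\mathcal A(V,W)+\mathcal A(W,V)=0$.

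Write $c_a=c(e_a)$ and put
$$\nabla^S_V=\bar\nabla_V-\tfrac12\sum_bc_b\,\mathcal A(V,e_b),\qquad D^S=\sum_ac_a\nabla^S_{e_a},\qquad c(\mathcal A)=\sum_{a<b}\mathcal A(e_a,e_b)c_ac_b.$$
Each $c_b\mathcal A(V,e_b)$ is skew-Hermitian, and its commutator with $c_a$ is $2\delta_{ab}\mathcal A(V,e_b)$. So $\nabla^S$ is metric and $[\nabla^S_V,c(W)]=c(\nabla_VW)$. The endomorphism $c(\mathcal A)$ is Hermitian.

**The remainder.** The operator
$$\mathcal Z=D-D^S-\tfrac12c(H)-\tfrac12c(\mathcal A)$$
is $\mathcal F$-linear on $\mathcal T$, hence an endomorphism of $S$. For $V=\nabla u$ with $u\in\mathcal E$, the Clifford relations give
$$\{D^S,c(V)\}=-2\nabla^S_V-\operatorname{tr}\operatorname{Hess}u,\qquad\{\tfrac12c(H),c(V)\}=-\langle H,V\rangle,$$
$$\{\tfrac12c(\mathcal A),c(V)\}=-\sum_bc_b\,\mathcal A(V,e_b).$$
Their sum is $-2\bar\nabla_V-\Delta u=\{D,c(V)\}$. Thus $\mathcal Z$ anticommutes with $c$.

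It remains to show that $\mathcal Z$ is Hermitian. Let $\delta$ be the Gram determinant of $n$ elements of $\mathcal V$, and put $\psi'=f\delta\psi$. Define a vector field $W$ by $\langle W,V\rangle=\operatorname{Re}\langle c(V)\psi',\phi\rangle$. Cramer's rule shows that $W\in\mathcal V$. Since $\nabla^S$ is a metric Clifford connection,
$$\operatorname{div}W=\operatorname{tr}\nabla W+\langle H,W\rangle=\operatorname{Re}\big(\langle(D-\mathcal Z)\psi',\phi\rangle-\langle\psi',(D-\mathcal Z)\phi\rangle\big).$$
Now $\int\operatorname{div}W\,d\mu=0$ and $D$ is symmetric. So the function
$$f\delta\operatorname{Re}\big(\langle\mathcal Z\psi,\phi\rangle-\langle\psi,\mathcal Z\phi\rangle\big)$$
is integrable with integral zero, for every $f\in\mathcal F$. Varying $f$ and $\delta$ gives $\mathcal Z=\mathcal Z^*$. Theorem A is proved. ∎

## 6. Bounded sectional curvature

We use Fukaya's description of the limit [F, §§3–4]; see also [CFG]. Along a subsequence there are a finite disjoint union $Y$ of open $m$-balls, a compact set $Y_1\subset Y$, and local diffeomorphisms $p_i:Y\to M_i$ with $p_i(Y_1)=M_i$. These are exponential maps written in harmonic coordinates. They have the following properties.

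* The pulled back metrics converge to $g$ in $C^{1,\alpha}_{\rm loc}$ for all $\alpha<1$, and $p_i\to p:Y\to X$ locally uniformly.
* The local deck transformations of $p_i$ converge to a closed pseudogroup $\mathcal G$ of isometries, and $p$ is the metric quotient map. On each ball, $\mathcal G$ is generated near the identity by a nilpotent Lie algebra $\mathfrak n$ of Killing fields.
* $\mathcal G$ preserves a smooth metric $g'$ in a $C^1$-compatible smooth structure, obtained by smoothing the metrics of $M_i$. In particular, the slice and principal orbit theorems apply.

Killing's equation and elliptic regularity show that the elements of $\mathfrak n$ are $C^{1,\alpha}$.

Trivialize $p_i^*\Sigma M_i$ by spin lifts of the orthonormalized coordinate frames. This identifies it with $\Sigma Y$. The deck transformations act on $p_i^*\Sigma M_i$. Two points of a fixed compact set with the same image are related by a deck transformation on a ball of uniform size. These maps are isometries, so they are bounded in $C^{2,\alpha}$, and their actions on spinors subconverge. Once the subsequence is fixed in Step 1, let $\hat{\mathcal G}$ be generated by all such subsequential limits.

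**Step 1: lifting sections.** Put $v_i=\operatorname{vol}M_i$. Fix $\chi\in C_c^\infty(Y;[0,1])$ equal to $1$ near $Y_1$. For compact $Y_2\subset Y$ and all $x\in M_i$, we claim that
$$v_i\,\#\big(p_i^{-1}(x)\cap Y_2\big)\le C(Y_2),\qquad v_i\sum_{p_i(y)=x}\chi(y)\ge C^{-1}. \tag{6.1}$$

Fix a small $s>0$. Lifting a short geodesic injects $p_i^{-1}(x)\cap Y_2$ into the fibre over any $x'\in B(x,s)$, inside the $s$-neighbourhood of $Y_2$. Integrate over $x'$ and use $\operatorname{vol}B(x,s)\ge v_i/C$. This proves the first bound.

For the second, write $x=p_i(y)$ with $y\in Y_1$. The ball $B(y,s)$ has volume bounded below. So some $x'\in B(x,s)$ has at least $1/(Cv_i)$ preimages in it. Lifting a geodesic from $x'$ to $x$ gives as many preimages of $x$ in $B(y,2s)$, where $\chi=1$.

By (6.1), pullback is uniformly bounded into $L^2_{\rm loc}$ and $W^{1,2}_{\rm loc}$, and $p_*(\chi\operatorname{vol}_g)$ is comparable to $\mu$. Approximation by continuous functions shows that $f_i\to f$ implies $f_i\circ p_i\to f\circ p$ in $L^2_{\rm loc}$.

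Pass to a subsequence such that $p_i^*\psi_i^k\to\Psi^k$ for $k\in I$, strongly in $L^2_{\rm loc}$ and weakly in $W^{1,2}_{\rm loc}$. Then $\langle\Psi^k,\Psi^l\rangle=G^{kl}\circ p$, so $p^*S$ embeds isometrically in $\Sigma Y$. This defines an injective lifting map $\phi\mapsto\tilde\phi$ on $L^2(S)$.

Approximation by elementary sequences shows that $\phi_i\to\phi$ implies $p_i^*\phi_i\to\tilde\phi$ in $L^2_{\rm loc}$. Lifts are therefore $\hat{\mathcal G}$-invariant. If $\phi\in\operatorname{dom}D$, we can take $\phi_i$ bounded in $W^{1,2}$, so $\tilde\phi\in W^{1,2}_{\rm loc}$. The equations $D_g\Psi^k=\lambda^k\Psi^k$ give $D_g\tilde\phi=\widetilde{D\phi}$.

**Step 2: every invariant spinor is a lift.** Let $\Psi\in W^{1,2}_{\rm loc}$ be invariant. Define
$$w_i(y)=\frac{\chi(y)}{\sum_{p_i(y')=p_i(y)}\chi(y')},\qquad\phi_i(x)=\sum_{p_i(y)=x}w_i(y)\Psi(y)\in\Sigma_xM_i.$$
By (6.1), $w_i+|\nabla w_i|\le Cv_i$, and the sum has at most $C/v_i$ terms. Cauchy–Schwarz shows that $\phi_i$ is bounded in $W^{1,2}(M_i,\mu_i)$.

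On a small ball $O\subset Y$,
$$p_i^*\phi_i-\Psi=\sum_\gamma(w_i\circ\gamma)(\gamma^*\Psi-\Psi).$$
The sum runs over the at most $C/v_i$ deck transformations on $O$ whose image meets $\operatorname{supp}\chi$. By compactness of these maps and invariance of $\Psi$, we have $\max_\gamma\|\gamma^*\Psi-\Psi\|_{L^2(O)}\to0$. Hence $p_i^*\phi_i\to\Psi$. By Lemma 3.1(a), $\Psi$ is the lift of an element of $\operatorname{dom}D$.

Each small element $\exp(\xi/2)$, $\xi\in\mathfrak n$, has a lift in $\hat{\mathcal G}$. It agrees up to sign with the continuous lift of the flow. Squaring shows that $\hat{\mathcal G}$ contains the continuous lifts of the flows of $\mathfrak n$.

At a principal point the isotropy group acts trivially on a slice, and its fixed spinors form a vector bundle over the slice. Invariant spinors restrict to sections of this bundle. Conversely, its compactly supported $C^1$ sections extend invariantly by the slice theorem. This proves Theorem B(1).

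**Step 3: the singular set.** Suppose $\xi\in\mathfrak n$ vanishes at $y$. Its flow preserves the norm $(|\xi'(y)|^2+|\nabla\xi'(y)|^2)^{1/2}$ on $\mathfrak n$. So $\operatorname{ad}\xi$ is both skew and nilpotent, and $\xi$ is central.

The isotropy algebra $\mathfrak n_y$ is therefore abelian and locally constant along the orbit. By the slice theorem it contains the isotropy algebras of all nearby points. In $g'$-normal coordinates at $y$, it acts faithfully by rotations of mutually orthogonal 2-planes. A point with nonzero isotropy algebra has zero component in one of these planes.

Thus $Y\setminus Y_0$ lies locally in finitely many submanifolds of codimension two. For $F=X\setminus X_0$, the comparison of measures in Step 1 gives
$$\mu\{\operatorname{dist}(\cdot,F)<s\}\le Cs^2.$$
The function $\log(\operatorname{dist}(\cdot,F)/s^2)/\log(1/s)$, truncated to $[0,1]$, then has energy $O(1/\log(1/s))$. So $F$ has zero capacity, and (Cap) proves Theorem B(3).

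**Step 4: the coefficients.** For $u\in\mathcal E$, Schauder estimates give $u_i\circ p_i\to\tilde u:=u\circ p$ in $C^2_{\rm loc}$. Hence $\Delta u$, $\langle\nabla u,\nabla v\rangle$ and $\operatorname{Hess}u(\nabla v,\nabla w)$ lift to the same expressions in $\tilde u,\tilde v,\tilde w$.

Gradients of invariant Lipschitz functions span the horizontal space at principal points. By density of $\mathcal E$, so do the $\nabla\tilde u$, almost everywhere. This identifies $p^*TX$ with the horizontal bundle.

By (5.1) and (5.2), $c$ and $\bar\nabla$ lift to the Clifford multiplication and spin connection of $g$. Therefore $\mathcal A(V,W)$ is Clifford multiplication by the vertical part of $\nabla_VW$, which is $A(V,W)$. This gives the formulas for $\mathcal A$ and $\nabla^S$. The formula for $H$ follows from
$$\sum_j\operatorname{Hess}\tilde u(\xi_j,\xi_j)=-\sum_j\langle\nabla_{\xi_j}\xi_j,\nabla\tilde u\rangle,\qquad-\sum_j\nabla_{\xi_j}\xi_j=\nabla\log|\xi_1\wedge\dots\wedge\xi_{m-n}|.$$
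The last vector is horizontal because $\mathfrak n$ is unimodular.

The horizontal part of $D_g$ is $\sum_a c_a\bar\nabla_{e_a}=D^S+c(\mathcal A)$. For the vertical part, invariance under the flow of $\xi_j$ gives Kosmann's formula
$$\nabla_{\xi_j}\Psi=\frac14\sum_{s,t}\langle\nabla_{E_s}\xi_j,E_t\rangle\,c(E_s)c(E_t)\Psi,$$
where $(E_s)$ is the frame consisting of the $e_a$ and the $\xi_k$. Insert this in $\sum_jc(\xi_j)\nabla_{\xi_j}\Psi$. There are three kinds of terms.

* If $E_s,E_t$ are both horizontal, use $\langle\nabla_{e_a}\xi_j,e_b\rangle=-\langle A(e_a,e_b),\xi_j\rangle$. These terms sum to $-\frac12c(\mathcal A)$.
* If exactly one is horizontal, use the symmetry of the second fundamental form of the orbit. These terms sum to $\frac12c(H)$.
* If both are vertical, put $\tau_{jkl}=\langle[\xi_j,\xi_k],\xi_l\rangle$. The Koszul formula for Killing fields gives $2\langle\nabla_{\xi_k}\xi_j,\xi_l\rangle=\tau_{kjl}+\tau_{klj}+\tau_{jlk}$. All traces of $\tau$ vanish by unimodularity. So these terms sum to $-\frac18\sum\tau_{jkl}\,c(\xi_j)c(\xi_k)c(\xi_l)$.

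Comparison with (1.1) identifies $\mathcal Z$. All coefficients involve at most one derivative of $g$ and of the $\xi_j$, so they are locally $C^{0,\alpha}$ on $Y_0$. Theorem B is proved. ∎

**Example.** The potential can be unbounded at the singular set. Let $S^1$ act on $S^4\subset\mathbb C^2\oplus\mathbb R$ by scalar multiplication on $\mathbb C^2$. This action lifts to spinors. Divide $S^4\times\mathbb R$ by $(x,s)\mapsto(e^{2\pi\sqrt{-1}/i}x,\,s+i^{-2})$, and use the induced spin structure. Then $X=S^4/S^1$ and $r=4$. The norm of $A$ is a nonzero constant multiple of $1/\sin t$, where $t$ is the distance from a pole.

## 7. The noncollapsed case

We prove Theorem C. By [CC], $n=m$ and $\mu$ is normalized Hausdorff measure.

**Step 1: the extra terms vanish.** Take $u^1,\dots,u^m\in\mathcal E$. Let $\delta_i$ and $(\kappa_i^{ab})$ be the determinant and adjugate of the Gram matrix of the $\nabla u_i^a$. Every vector $W$ on $M_i$ satisfies
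$$\delta_iW=\sum_{a,b}\kappa_i^{ab}\langle W,\nabla u_i^a\rangle\nabla u_i^b.$$
Apply this to the vector in (5.3) and pass to the limit. We obtain $\delta\mathcal A=0$, where $\delta=\lim\delta_i$. Varying the $u^a$ gives $\mathcal A=0$.

Likewise $\delta_iD_i=\sum\kappa_i^{ab}c(\nabla u_i^a)\nabla_{\nabla u_i^b}$, which gives $D=D^S$ in the limit. Thus $\frac12c(H)+\mathcal Z=0$. Taking Hermitian and skew-Hermitian parts gives $\mathcal Z=0$ and $c(H)=0$. Step 2 shows that $r>0$, so $H=0$.

**Step 2: the rank is full.** Let $x\in X$ have tangent cone $\mathbb R^m$, and let $x_i\to x$. For small $s$ and large $i$, Cheeger–Colding theory provides harmonic almost splitting maps $w_i:B(x_i,4s)\to\mathbb R^m$ with $w_i(x_i)=0$. Their gradients are uniformly bounded, and their Hessians are bounded in $L^2$. Their Gram matrices $\Gamma_i$ are as close to the identity in mean as we wish.

By the canonical Reifenberg theorem [CJN, Theorem 7.10], $w_i$ is a diffeomorphism from $B(x_i,2s)$ onto its image. It distorts distances there by at most a small multiple of $s$. So the preimage of the Euclidean ball of radius $3s/2$ is contractible and contains $B(x_i,s)$.

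After a reflection, the Gram–Schmidt frame of $\nabla w_i^1,\dots,\nabla w_i^m$ is positively oriented, and it lifts to a spin frame on this set. We obtain pointwise orthonormal spinors $\sigma_i^1,\dots,\sigma_i^N$. They satisfy $|\nabla\sigma_i^k|\le C|\operatorname{Hess}w_i|$ wherever $\det\Gamma_i\ge\frac14$.

Let $\eta:\mathbb R\to[0,1]$ be smooth, equal to $0$ below $\frac14$ and to $1$ above $\frac12$. Let $\zeta:\Omega\to[0,1]$ be Lipschitz, supported in $B(x,s)$ and equal to $1$ on $B(x,s/2)$. The sequences
$$\phi_i^k=\zeta\,\eta(\det\Gamma_i)\,\sigma_i^k$$
are good. They subconverge to $N$ pointwise orthogonal sections $\phi^k\in\mathcal T$ of equal length. This length is not identically zero, because $\Gamma_i$ is close to the identity in mean. By Theorem A(2), $r=N$.

**Step 3: the smooth part.** Let $x\in X'$. The $w_i$ subconverge, strongly in $W^{1,2}_{\rm loc}$, to a harmonic map $w$ [AH2]. If the splitting is accurate enough and $s$ is small, elliptic estimates show that the Gram determinant of $w$ exceeds $\frac12$ on $O=B(x,s/2)$. So $(\phi^k)$ is an orthonormal frame of $S|_O$.

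Apply (5.1) to cutoffs of the $w_i^a$. It shows that Clifford multiplication by the Gram–Schmidt frame of $w$ has the standard matrices in the frame $(\phi^k)$.

The spin connection is traceless, so $\sum_k\operatorname{Im}\langle\nabla\phi_i^k,\phi_i^k\rangle=0$. In the limit, $\nabla^S=\bar\nabla$ is traceless in the frame $(\phi^k)$. By Schur's lemma, two Clifford connections on an irreducible module differ by a scalar 1-form. Hence $\nabla^S$ is the classical spin connection on $O$.

Cover $X'$ by countably many such balls and take a diagonal subsequence. For two balls, the matrix of inner products of the two families on $M_i$ lies in the closed set $[0,1]\cdot\mathrm{Spin}(m)$. So on the overlap the limit frames differ by a $\mathrm{Spin}(m)$-valued $W^{1,2}$ function. It covers the smooth transition function of the tangent frames. Locally it is therefore a smooth lift times a $\{\pm1\}$-valued $W^{1,2}$ function, and the latter is locally constant.

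These transition functions define an orientation and a spin structure on $X'$, with $S|_{X'}=\Sigma X'$. Moreover $C_c^\infty(\Sigma X')\subset\mathcal T$, and $D$ acts there as the classical Dirac operator. By elliptic regularity, every element of $\operatorname{dom}D$ with compact support in $X'$ lies in the graph closure of $C_c^\infty(\Sigma X')$. These elements form a core by (Cap). Theorem C is proved. ∎
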